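\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\supp}{\operatorname{supp}}
\DeclareMathOperator*{\esssup}{ess\,sup}

\title{Sharp bounds for $\delta$-incidences between separated points and lines}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
F\"assler, Orponen and Pinamonti proved that $m$ points and $n$ lines in the plane, all $\delta$-separated, have $O(\delta^{-1/3}(mn)^{2/3})$ $\delta$-incidences. We determine, up to a factor $\delta^{o(1)}$, the maximal number of $\delta$-incidences between $m$ points that are $\rho$-separated and $n$ lines that are $\epsilon$-separated, for all $m,n$ and all $\rho,\epsilon\ge\delta$. This gives power improvements of their rich-point theorem and of the bounds of Guth--Solomon--Wang and Fu--Gan--Ren for separated lines. We also prove a sharp incidence bound for configurations with arbitrary multiscale profiles. The proof applies the Furstenberg set estimate infinitesimally and integrates the result by means of a monotone potential.
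\end{abstract}

\maketitle

\section{Introduction}

We write points as $(X,T)$ and identify the line $\{t=Yx+S\}$ with $(Y,S)$. Distances between lines are measured in these coordinates. Let $P\subset[-1,1]^2$ be a set of $m$ points and $L\subset[-1,1]^2$ a set of $n$ lines. A \emph{$\delta$-incidence} is a pair $(p,\ell)\in P\times L$ with $\operatorname{dist}(p,\ell)\le\delta$, and $I_\delta(P,L)$ is the number of such pairs. We write $A\lessapprox B$ if $A\le C_\eta\delta^{-\eta}B$ for every $\eta>0$, and $A\approx B$ if $A\lessapprox B\lessapprox A$.

\subsection{Previous results}
For exact incidences, Szemer\'edi and Trotter \cite{ST} proved that $I_0\lesssim(mn)^{2/3}+m+n$. For $\delta$-separated $P$ and $L$, F\"assler, Orponen and Pinamonti \cite[Theorem 1.2]{FOP} proved
\begin{equation}\label{FOP1}
I_\delta(P,L)\lesssim\delta^{-1/3}(mn)^{2/3}.
\end{equation}
They noted that this cannot be improved without stronger separation, and deduced it from a more general theorem. Let $L$ be $\epsilon$-separated, $\epsilon\ge\delta$, and let $P_k$ be a $\delta$-separated set of points, each $\delta$-incident to at least $k\ge2$ lines. Then \cite[Theorem 2.4]{FOP} gives
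\begin{equation}\label{FOP2}
|P_k|\lesssim n^2\epsilon^{-1}k^{-3}.
\end{equation}
In the range $k>\delta^{1-\eta}\epsilon^{-2}$, Guth, Solomon and Wang \cite{GSW} proved $|P_k|\lessapprox\epsilon^{-4}k^{-3}$. The theorem of Fu, Gan and Ren \cite{FGR} improves this to
\begin{equation}\label{FGR}
|P_k|\lessapprox n\epsilon^{-2}k^{-3}.
\end{equation}
These two bounds are sharp when $n\sim\epsilon^{-2}$.

Under dimensional non-concentration hypotheses there are sharp estimates of Fu and Ren \cite{FR}, the Furstenberg set estimate of Orponen--Shmerkin and Ren--Wang \cite{OS,RW}, and its variants \cite{DW,WW,OS2}. To our knowledge, the extremal problem for separated sets of prescribed cardinalities has remained open, even in the setting of \eqref{FOP2}.

\subsection{New results}
Let $\delta\le\rho,\epsilon\le1$, $1\le m\le\rho^{-2}$ and $1\le n\le\epsilon^{-2}$. Let $\mathcal I$ be the maximum of $I_\delta(P,L)$ over $\rho$-separated $P$ with $|P|\le m$ and $\epsilon$-separated $L$ with $|L|\le n$. Put $\kappa=\delta/(\rho\epsilon)$ and
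\begin{align*}
G&=\delta\min\big\{(mn)^{2/3}(\rho\epsilon)^{-2/3},\ n\rho^{-2},\ m\epsilon^{-2}\big\},\\
H&=\min\big\{\kappa^{1/3}m^{2/3}n^{1/2},\ \ \delta^{1/3}\rho^{-1}m^{1/3}n^{2/3}+\kappa^{1/3}\rho^{-1/6}(mn)^{1/2}\big\},\\
H'&=\min\big\{\kappa^{1/3}m^{1/2}n^{2/3},\ \ \delta^{1/3}\epsilon^{-1}m^{2/3}n^{1/3}+\kappa^{1/3}\epsilon^{-1/6}(mn)^{1/2}\big\},\\
\Sigma&=(m+n)+(mn)^{2/3}+(\kappa mn)^{1/2}+G+H+H'.
\end{align*}

\begin{mainthm}\label{A}
Uniformly in all the parameters,
\[
\mathcal I\approx\min\{mn,\ m/\epsilon,\ n/\rho,\ \Sigma\}.
\]
\end{mainthm}

The term $(\kappa mn)^{1/2}$ comes from complete bipartite configurations, and $G$ from grids filling a rectangle. The terms $H$ and $H'$ come from flattened Szemer\'edi--Trotter configurations in which each point, respectively each line, is replaced by a cluster.

\begin{cor}\label{cor}
\textup{(i)} In the setting of \eqref{FOP2}, for every $k\ge2$,
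\[
|P_k|\lessapprox\frac{n^2}{\epsilon k^3}\Big(\frac kn+\frac1{\sqrt n}+\frac\delta\epsilon\Big).
\]
\textup{(ii)} If $\rho\epsilon\ge\delta$, then $\mathcal I\lessapprox(mn)^{2/3}+m+n$. If $\rho\epsilon<\delta$, then $m=n=\kappa^{1/2}$ gives $\mathcal I\approx\kappa^{1/3}(mn)^{2/3}$. Thus $\rho\epsilon=\delta$ is the threshold for the Szemer\'edi--Trotter bound.
\end{cor}

For example, take $\rho=\delta$, $\epsilon=\delta^{1/2}$, $m=\delta^{-7/8}$ and $n=\delta^{-3/4}$. The estimates \eqref{FOP1}, \eqref{FOP2} and \eqref{FGR} bound $\mathcal I$ by $\delta^{-17/12}$, $\delta^{-5/4}$ and $\delta^{-7/6}$, respectively. Theorem \ref{A} gives $\mathcal I\approx\delta^{-9/8}$.

Our second theorem refines \eqref{FOP1} without any extra separation. Let $\delta\to0$ along a sequence, and let $\Omega$ be a nonempty set of $\delta$-incidences between $\delta$-separated sets $P$ and $L$. Let $\sigma,\tau\colon[0,1]\to[0,1]$ be measurable. We say that $\Omega$ has \emph{profiles} $(\sigma,\tau)$ if the following hold for every $x\in[0,1]$.
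\begin{itemize}
\item Grouping the incidences by their line and by the $\delta^x$-grid interval containing $X$ gives at most $\delta^{\int_x^1\sigma-o(1)}|\Omega|$ groups, each of size at most $\delta^{-\int_x^1\sigma-o(1)}$.
\item The same holds with $\tau$ when we group by the point and by the $\delta^x$-grid interval containing $Y$.
\end{itemize}
Thus $\sigma(x)$ is the dimension at scale $\delta^x$ of the points on a line, and $\tau(x)$ is that of the lines through a point. Along a subsequence, every $\Omega$ has a subset of size $\delta^{o(1)}|\Omega|$ which has profiles (see Section \ref{s:pot}). Extend functions by zero to $\R$, and define
\[
c(u,v)=\begin{cases}\min\{1,u+v\},&u,v>0,\\0,&uv=0,\end{cases}
\qquad
(\sigma\star\tau)(z)=\esssup_{x}\,c\big(\sigma(x),\tau(z-x)\big).
\]

\begin{mainthm}\label{B}
If $\Omega$ has profiles $(\sigma,\tau)$, then
\[
|\Omega|\le\delta^{\int_0^1\sigma\star\tau-o(1)}\,|P|\,|L|.
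\]
The exponent is attained for every pair of step functions $\sigma,\tau$ with rational breakpoints.
\end{mainthm}

Using only the fact that $(\sigma\star\tau)(z)=1$ for $2-\int\sigma-\int\tau<z\le1$, one recovers \eqref{FOP1} up to $\delta^{-o(1)}$. Unlike \eqref{FOP1} and \eqref{FOP2}, all our upper bounds carry this subpolynomial loss.

\subsection{Method and inputs}
We use the phase-space branching function of Cohen, Pohoata and Zakharov \cite{CPZ}; see also \cite{C}. Submodularity makes this function differentiable almost everywhere on the relevant boundary plane, and there the Furstenberg estimate becomes a differential inequality. The main step, Proposition \ref{pot}, integrates this inequality. Theorem \ref{A} then reduces to a problem on sumsets, for which we adapt an argument of Ruzsa \cite{R}.

A nonempty family of dyadic $\Delta$-cubes is a \emph{$(\Delta,s,C)$-set} if each dyadic cube of side $\lambda\in[\Delta,1]$ contains at most a proportion $C\lambda^s$ of the family. A \emph{dyadic $\Delta$-tube} is the union of the lines whose parameters lie in a dyadic $\Delta$-square. Our main input is the following.

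\begin{thm}[Ren--Wang {\cite[Theorem 4.1]{RW}}; see also {\cite[Theorem 1.1]{OS2}}]\label{RW}
Let $s\in(0,1]$, $t\in(0,2]$ and $\theta<\min\{t,(s+t)/2,1\}$. For all sufficiently small $\eta>0$, and then all sufficiently small dyadic $\Delta$, the following holds. Let $\mathcal P$ be a $(\Delta,t,\Delta^{-\eta})$-set of squares in $[0,1)^2$, and let $\mathcal T$ be a family of dyadic $\Delta$-tubes. Suppose that each square of $\mathcal P$ meets all tubes of a subfamily of $\mathcal T$ whose slopes form a $(\Delta,s,\Delta^{-\eta})$-set in $[0,1)$. Then $|\mathcal T|\ge\Delta^{-s-\theta}$.
\end{thm}

The usual statement asks that the subfamilies have comparable sizes, which pigeonholing arranges. We also use the Szemer\'edi--Trotter theorem and Kneser's inequality \cite{K}: for nonempty compact subsets $A,B$ of a torus of total measure $d$, one has $|A+B|\ge\min\{d,|A|+|B|\}$.

\section{The branching function}

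Let $\delta\to0$ along a sequence, and let $\Omega$ be a nonempty set of $\delta$-incidences between $\delta$-separated sets $P$ and $L$. We pass to subsequences freely. Each $\omega=(X,T,Y,S)\in\Omega$ satisfies $T=XY+S+O(\delta)$. For two incidences $\omega,\omega'$ put
\[
d_1=|X-X'|,\qquad d_2=|Y-Y'|,\qquad d_3=|T-T'-Y(X-X')|.
\]
Note that $d_3=|S-S'+X'(Y-Y')|+O(\delta)$, so points and lines play symmetric roles.

Let $D=\{(x,y,z)\in[0,1]^3:z\le x+y\}$, ordered coordinatewise. For $v=(x,y,z)\in D$, partition $\Omega$ into \emph{$v$-cells} by recording three intervals:
\begin{itemize}
\item the $\delta^x$-grid interval containing $X$;
\item the $\delta^y$-grid interval containing $Y$, whose left endpoint we call $Y_0$;
\item the $\delta^z$-grid interval containing $T-Y_0X$.
\end{itemize}
Since $z\le x+y$, two elements of a $v$-cell satisfy $d_1\lesssim\delta^x$, $d_2\lesssim\delta^y$ and $d_3\lesssim\delta^z$. Conversely, the $\omega'$ satisfying such bounds for a fixed $\omega$ meet $O(1)$ $v$-cells. This gives the following facts.
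\begin{enumerate}
\item[(C1)] If $u\le v$ in $D$, a $v$-cell meets $O(1)$ $u$-cells, and a $u$-cell meets $O(\delta^{-|v-u|_1})$ $v$-cells.
\item[(C2)] The intersection of a $v$-cell and a $v'$-cell meets $O(1)$ $(v\vee v')$-cells.
\end{enumerate}
A $(1,1,1)$-cell has $O(1)$ elements, so $|\Omega|\lesssim\delta^{-3}$.

\begin{lemma}\label{unif}
After replacing $\Omega$ by a subset of size $\delta^{o(1)}|\Omega|$, there is a function $f\colon D\to[0,3]$ with the following property. Uniformly in $v$, there are $\delta^{-f(v)+o(1)}$ nonempty $v$-cells, and each has at most $\delta^{f(v)-o(1)}|\Omega|$ elements. Moreover $f(0)=0$, $f$ is nondecreasing and $1$-Lipschitz for the $\ell^1$ norm, and
\begin{equation}\label{submod}
f(v\vee v')+f(u)\le f(v)+f(v')\qquad(u,v,v'\in D,\ u\le v,\ u\le v').
\end{equation}
\end{lemma}

\begin{proof}
Take $o(1)$-dense sets $V\subset D$ with $|V|\le\log\log(1/\delta)$. Classify each $\omega$ by the dyadic sizes of its $v$-cells, $v\in V$. There are $\delta^{-o(1)}$ classes, and we keep the largest. For this class and $v\in V$, the number of nonempty $v$-cells times their maximal size is at most $\delta^{-o(1)}|\Omega|$. By (C1) the same holds uniformly for $v\in D$.

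By (C1), the logarithms of the cell counts, divided by $\log(1/\delta)$, are monotone and $1$-Lipschitz up to $o(1)$. A subsequence therefore converges uniformly to some $f$. The $v$-cell of a uniformly random $\omega\in\Omega$ has entropy $(f(v)+o(1))\log(1/\delta)$. So \eqref{submod} follows from (C1), (C2) and the submodularity of entropy.
\end{proof}

Write $M=f(1,0,1)$, $N=f(0,1,1)$ and $E=f(1,1,1)$. Then
\begin{equation}\label{MNE}
|P|\ge\delta^{-M+o(1)},\qquad|L|\ge\delta^{-N+o(1)},\qquad|\Omega|=\delta^{-E+o(1)}.
\end{equation}

\begin{lemma}\label{local}
Let $v_0=(x,y,x+y)\in D$ with $x+y<1$. Suppose that
\[
\phi(v):=f(v_0+v)-f(v_0)=av_1+bv_2+wv_3+o(|v|)\qquad(v\in D,\ v\to0),
\]
where $a,b,w\in[0,1]$. Then $w\ge c(a,b)$.
\end{lemma}

\begin{proof}
We may assume $a,b>0$. Put $t=a+w$, fix $\theta<\min\{t,(b+t)/2,1\}$, and take a small $\eta$ as in Theorem \ref{RW} with $s=b$. Fix $\lambda>0$ so small that the error in the expansion of $\phi$ is at most $\eta\lambda/4$ on $D\cap[0,\lambda]^3$. Let $\Delta\sim\delta^\lambda$ be dyadic.

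The $v_0$-cells of at least half the average size contain at least half of $\Omega$. Hence there are $\delta^{-f(v_0)+o(1)}$ of them. By (C1) and Markov's inequality, one of them, $Q$, meets at most $\delta^{-\phi(v)-o(1)}$ of the $(v_0+v)$-cells for both $v=(\lambda,0,\lambda)$ and $v=(0,\lambda,\lambda)$.

Let $X_0,Y_0,T_0$ be the left endpoints of the three intervals defining $Q$. On $Q$ put
\[
\tilde X=\frac{X-X_0}{\delta^x},\qquad\tilde Y=\frac{Y-Y_0}{\delta^y},\qquad\tilde T=\frac{T-Y_0X-T_0}{\delta^{x+y}},\qquad\tilde S=\tilde T-\tilde X\tilde Y.
\]
The point $(\tilde X,\tilde T)\in[0,1)^2$ lies on the line $(\tilde Y,\tilde S)$. This change of variables divides $d_1,d_2,d_3$ by $\delta^x,\delta^y,\delta^{x+y}$. So the rescaled points occupy at most $\delta^{-\phi(\lambda,0,\lambda)-o(1)}$ $\Delta$-squares, and the rescaled lines occupy at most $\delta^{-\phi(0,\lambda,\lambda)-o(1)}$ $\Delta$-tubes. For the uniform probability on $Q$ and $0\le u\le\lambda$, Lemma \ref{unif} gives:
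\begin{itemize}
\item the point lies in a given $\delta^u$-square with probability at most $\delta^{\phi(u,0,u)-o(1)}$;
\item the point lies in a given $\Delta$-square, and the slope in a given $\delta^u$-interval, with probability at most $\delta^{\phi(\lambda,u,\lambda)-o(1)}$.
\end{itemize}

Keep the $\Delta$-squares of at least half the average mass. Their total mass is at least $1/2$, and each has mass $\delta^{\phi(\lambda,0,\lambda)+o(1)}$. They therefore form a $(\Delta,t,\Delta^{-\eta})$-set. Conditionally on any one of them, the slope lies in a given $\delta^u$-interval with probability at most $\Delta^{-\eta/2-o(1)}\delta^{bu}$. Dyadic pigeonholing of the masses yields a $(\Delta,b,\Delta^{-\eta})$-set of occupied slope intervals. For each such interval choose an occupied tube meeting the square.

Theorem \ref{RW} now gives $b+w+\eta/4\ge b+\theta$. As $\eta$ and $\theta$ were arbitrary, $w\ge\min\{a+w,(a+b+w)/2,1\}$. Since $a>0$, this forces $w\ge\min\{a+b,1\}$.
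\end{proof}

\section{The potential}\label{s:pot}

Let $f_1,f_2\in[0,1]$ be the upper right Dini derivatives of $f$ in its first and second variables. By \eqref{submod}, $f_1(x,y,z)$ is nonincreasing in $(y,z)$, and $f_2(x,y,z)$ is nonincreasing in $(x,z)$. For $z\in[0,1]$ define Borel functions on $[0,z)$ by
\[
a_z(x)=\lim_{\zeta\uparrow z}f_1(x,\zeta-x,\zeta),\qquad b_z(y)=\lim_{\zeta\uparrow z}f_2(\zeta-y,y,\zeta),
\]
and extend them by zero to $\R$. If $z\le z'$, then $a_z\ge a_{z'}$ and $b_z\ge b_{z'}$ on $[0,z)$. Both families are left-continuous in $z$, pointwise and in $L^1$. Put
\[
g(x,y)=f(x,y,x+y),\qquad\gamma(z)=(a_z\star b_z)(z).
\]
We will often use the following consequence of monotonicity:
\begin{equation}\label{gmono}
\gamma(z)\ge(a_h\star b_{h'})(z)\qquad(0\le z\le\min\{h,h'\}).
\end{equation}

\begin{prop}\label{pot}
There is a function $\Psi$ on $[0,1]$ with $\Psi(0)=0$ such that
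\begin{align}
g(x,y)&=\Psi(z)+\int_0^xa_z+\int_0^yb_z&&(x,y\ge0,\ z=x+y\le1),\label{rep}\\
\Psi(z')-\Psi(z)&\ge\int_z^{z'}\gamma&&(0\le z\le z'\le1).\label{growth}
\end{align}
Moreover, for almost every $(x,y)$, with $z=x+y$,
\begin{equation}\label{pde}
\partial_xg-a_z(x)=\partial_yg-b_z(y)\ge c\big(a_z(x),b_z(y)\big).
\end{equation}
\end{prop}

\begin{proof}
Almost every $(x,y)$ in the open triangle has the following properties: $g$ is differentiable at $(x,y)$; $x$ is a Lebesgue point of $a_q$ for every rational $q$; and the functions $\zeta\mapsto a_\zeta(x)$ and $\zeta\mapsto b_\zeta(y)$, which are monotone near $z=x+y$, are continuous at $z$. Fix such a point and put $v_0=(x,y,z)$.

Let $x<q<z<q'\le1$ with $q,q'$ rational. For $(\xi,y',z')\in D$ close enough to $v_0$, monotonicity gives
\[
a_{q'}(\xi)\le f_1(\xi,y',z')\le a_q(\xi).
\]
We may take $q,q'$ arbitrarily close to $z$. Hence, as $v=(x',y',z')\to v_0$ in $D$,
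\begin{align*}
f(v)&=g(z'-y',y')+\int_{z'-y'}^{x'}f_1(\xi,y',z')\,d\xi\\
&=g(z'-y',y')+a_z(x)(x'+y'-z')+o(|v-v_0|).
\end{align*}
So $f$ is differentiable at $v_0$ relative to $D$. Its first partial derivative is $a_z(x)$. The second is $f_2(v_0)$, which equals $b_z(y)$ by the continuity assumption. Call the third $w\in[0,1]$. Then $\partial_xg=a_z(x)+w$ and $\partial_yg=b_z(y)+w$, and Lemma \ref{local} gives \eqref{pde}.

For $0\le x\le z$ consider
\[
g(x,z-x)-\int_0^xa_z-\int_0^{z-x}b_z.
\]
This is Lipschitz in $x$. For almost every $z$ its $x$-derivative vanishes almost everywhere, by \eqref{pde}, so it is independent of $x$. By left-continuity it is independent of $x$ for every $z$. This defines $\Psi$ satisfying \eqref{rep} and $|\Psi(z)|\le2z$.

For almost every $x$ and all $x\le z<z'$, monotonicity of $a$ and $b$ together with \eqref{pde} gives
\[
\Psi(z')-\Psi(z)\ge g(x,z'-x)-g(x,z-x)-\int_{z-x}^{z'-x}b_{z'}\ge\int_z^{z'}c\big(a_\zeta(x),b_\zeta(\zeta-x)\big)\,d\zeta.
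\]
Thus $\Psi$ is nondecreasing, and $\Psi'(z)\ge c(a_z(x),b_z(z-x))$ for almost every pair $x<z$. By Fubini's theorem $\Psi'\ge\gamma$ almost everywhere. This proves \eqref{growth}.
\end{proof}

Put $J=\Psi(1)$, $r=\int a_1$ and $s=\int b_1$. By \eqref{rep}, $M=r+J$ and $N=s+J$. Also $E-N=\int_0^1f_1(x,1,1)\,dx\le r$. Therefore
\begin{equation}\label{EJ}
E\le M+N-J,\qquad J\ge\int_0^1\gamma.
\end{equation}

\begin{proof}[Proof of Theorem \ref{B}]
Up to bounded subdivisions, the groups in the definition of profiles are the $(x,1,1)$-cells and the $(1,x,1)$-cells. So the subset given by Lemma \ref{unif} always has the profiles $f_1(\cdot,1,1)$ and $f_2(1,\cdot,1)$. Profiles are unique almost everywhere, and they pass to subsets of density $\delta^{o(1)}$. Thus, if $\Omega$ has profiles $(\sigma,\tau)$, then $\sigma=f_1(\cdot,1,1)\le a_1$ and $\tau\le b_1$ almost everywhere. The inequality follows from \eqref{MNE}, \eqref{gmono} and \eqref{EJ}.

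For sharpness, let $\sigma,\tau$ be constant on the intervals $[i/j_0,(i+1)/j_0)$. For a multiple $j$ of $j_0$ put
\[
W_\sigma=\bigcup_{0\le i<j}\Big[\frac ij,\frac{i+\sigma(i/j)}j\Big),
\]
define $W_\tau$ likewise, and let $W=(W_\sigma+W_\tau)\cap[0,1]$. The function $\sigma\star\tau$ is constant on each interval $(i/j_0,(i+1)/j_0)$. In all but $j_0$ of the intervals $[i/j,(i+1)/j)$, the set $W$ occupies at most the proportion $\sigma\star\tau$. So $|W|\le\int_0^1\sigma\star\tau+j_0/j$.

Let $\delta=2^{-\nu}$. Let $\mathcal D(W)$ be the set of numbers in $[0,1)$ whose nonzero binary digits occur only at positions $i$ with $i/\nu\in W$. For $X\in\mathcal D(W_\sigma)$, $Y\in\mathcal D(W_\tau)$ and $S\in\mathcal D(W)-1$, let $T$ be $XY+S$ rounded down to a multiple of $\delta$. These quadruples form $\Omega$, and their points and lines form $P$ and $L$. We have
\[
T+1=\sum_{i/\nu\in W}c_i2^{-i}+O(\nu\delta),\qquad c_i\in\{0,\dots,\nu+1\}.
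\]
Since $W$ is a union of $O_j(1)$ intervals, $T$ takes at most $\nu^{O_j(1)}\delta^{-|W|}$ values. Consequently
\[
|P|\le\delta^{-|W_\sigma|-|W|-o(1)},\qquad|L|=\delta^{-|W_\tau|-|W|+o(1)},\qquad|\Omega|=\delta^{-|W_\sigma|+o(1)}|L|.
\]
So $|\Omega|\ge\delta^{|W|+o(1)}|P||L|$. An incidence is determined by its line and $X$, and also by its point and $Y$. Counting digits then shows that $\Omega$ has profiles $(1_{W_\sigma},1_{W_\tau})$. Letting $j\to\infty$ slowly gives profiles $(\sigma,\tau)$ and the exponent $\int_0^1\sigma\star\tau$.
\end{proof}

\section{A sumset lemma}

Below, $\supp$ denotes essential support. Note that $\star$ is commutative.

\begin{lemma}\label{sumset}
Let $\sigma,\tau\colon\R\to[0,1]$ be measurable and compactly supported, with integrals $R,K>0$. Let $[y_0,y_1]$ be the convex hull of $\supp\tau$.
\begin{enumerate}
\item[(a)] For each $y\in\supp\tau$, we have $\sigma\star\tau\ge\sigma(\cdot-y)$ almost everywhere.
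\item[(b)] $\int\sigma\star\tau\ge\min\{R+y_1-y_0,\ R+K+\min(R,K)\}\ge R+K$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Average $\sigma(\cdot-y')$ over $y'\in\{\tau>0\}\cap(y-\eta,y+\eta)$. The average is at most $\sigma\star\tau$, and it tends to $\sigma(\cdot-y)$ in $L^1$ as $\eta\to0$.

(b) We run Ruzsa's argument \cite{R} in the cylinder $\R\times(\R/\Z)$. Let $\mathcal A=\{(x,\theta):0<\theta<\sigma(x)\}$, and define $\mathcal B$ from $\tau$ in the same way. Take compact sets $A\subset\mathcal A$ and $B\subset\mathcal B$ of nearly full measure, consisting of density points of $\mathcal A$ and $\mathcal B$. Then $1_{\mathcal A}*1_{\mathcal B}>0$ on $A+B$. So the fibre of $A+B$ over $z$ lies in the arc $[0,(\sigma\star\tau)(z)]$, and $|A+B|\le\int\sigma\star\tau$.

Let $u_0,u_1\in B$ have the smallest and the largest first coordinate, and let $d$ be the difference of these coordinates. Let $\pi$ be the quotient map by $\Z(u_1-u_0)$. Its image is a torus of measure $d$, and $|\pi B|=|B|$. Let $A_j$ and $C_j$ be the compact sets of points with at least $j$ preimages in $A$ and in $A+B$, respectively. Then $|A|=\sum|A_j|$, $|A+B|=\sum|C_j|$, and
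\[
C_{j+1}\supset A_j+\pi u_0,\qquad C_j\supset A_j+\pi B.
\]
If $|C_1|=d$, the first inclusion gives $|A+B|\ge d+|A|$. Otherwise Kneser's inequality gives $|C_j|\ge|A_j|+|B|$ whenever $A_j\ne\emptyset$. If $A_2\ne\emptyset$, summing gives $|A+B|\ge|A|+2|B|$. If $A_2=\emptyset$, then $|A+B|\ge|C_1|+|C_2|\ge2|A|+|B|$. Finally let $|A|\to R$ and $|B|\to K$, which forces $d\to y_1-y_0$.
\end{proof}

\section{The upper bound in Theorem \ref{A}}

By compactness, it suffices to treat sequences with $\delta\to0$, $\rho=\delta^{\alpha+o(1)}$ and $\epsilon=\delta^{\beta+o(1)}$, where $\alpha,\beta\in[0,1]$. We apply Lemma \ref{unif} to the set of all $\delta$-incidences. The \emph{mirror} of a statement is obtained by exchanging points and lines, that is, $a\leftrightarrow b$, $r\leftrightarrow s$ and $\alpha\leftrightarrow\beta$.

\subsection{Consequences of separation}
If $x,z\ge\alpha$, an $(x,y,z)$-cell involves only $\delta^{-o(1)}$ points, so $f(x,y,z)=f(1,y,1)$. With the mirror statement, this gives
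\begin{equation}\label{sep}
\begin{aligned}
&a_z=0\ \text{on }[\alpha,\infty),&&g(z,0)=M\ \text{for }z\ge\alpha,\\
&b_z=0\ \text{on }[\beta,\infty),&&g(0,z)=N\ \text{for }z\ge\beta.
\end{aligned}
\end{equation}
Put $F(z)=\int_z^1\gamma$, a nonincreasing $1$-Lipschitz function. By Proposition \ref{pot},
\begin{equation}\label{mass}
\begin{aligned}
\textstyle\int a_z&=r+J-\Psi(z)\ge r+F(z)&&(z\ge\alpha),\\
\textstyle\int b_z&=s+J-\Psi(z)\ge s+F(z)&&(z\ge\beta).
\end{aligned}
\end{equation}
In particular,
\begin{equation}\label{room}
F(\alpha)\le\alpha-r,\qquad F(\beta)\le\beta-s.
\end{equation}

\begin{lemma}
Let $\beta\le\zeta\le h\le1$. The following statements and their mirrors hold:
\begin{align}
&\int_{\beta-y}^{h-y}a_h\le\beta-y&&\text{for }y\in\supp b_h,\label{pack}\\
&J\ge s+2F(\zeta)-(x+\beta-\zeta)_+&&\text{for }x\in\supp a_h.\label{double}
\end{align}
\end{lemma}

\begin{proof}
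For $y\le\beta\le z$, \eqref{rep} and \eqref{sep} give $g(z-y,y)=N-\int_y^\beta b_z+\int_0^{z-y}a_z$. Therefore
\[
g(h-y,y)-g(\beta-y,y)\le\beta-y+\int_{\beta-y}^{h-y}a_h.
\]
For almost every $y$ with $b_h(y)>0$, \eqref{pde} shows that the left side is at least $2\int_{\beta-y}^{h-y}a_h$. This proves \eqref{pack} for these $y$, and by continuity on all of $\supp b_h$.

By \eqref{gmono} and Lemma \ref{sumset}(a), $\gamma\ge b_\zeta(\cdot-x)$ almost everywhere on $[0,\zeta]$. So $\int_0^\zeta\gamma\ge\int b_\zeta-(x+\beta-\zeta)_+$. Now \eqref{double} follows from \eqref{mass} and $J\ge\int_0^\zeta\gamma+F(\zeta)$.
\end{proof}

\subsection{The six alternatives}

\begin{prop}\label{six}
Put $e=r+s+1-\alpha-\beta$. At least one of the following holds.
\begin{enumerate}
\item[(A0)] $\min\{r,s\}\le0$.
\item[(A1)] $J\ge r+s$.
\item[(A2)] $e\le0$.
\item[(A3)] $J\ge r+s+3-2\alpha-2\beta$, $r\le2\alpha-1$ and $s\le2\beta-1$.
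\item[(A4)] $J\ge s+2e$, and either $r+e\le2\alpha-\beta$ or $r+s+2e\le\alpha$.
\item[(A5)] $J\ge r+2e$, and either $s+e\le2\beta-\alpha$ or $r+s+2e\le\beta$.
\end{enumerate}
\end{prop}

\begin{proof}
By symmetry assume $\beta\le\alpha$. Call $z\in[0,1]$ \emph{thin} if $a_z(x)+b_z(z-x)\le1$ for almost every $x$. If $z$ is not thin, then $\gamma(z)=1$. The level $0$ is thin, and by $L^1$ left-continuity an increasing limit of thin levels is thin. So there is a largest thin level $h$, and $F(z)=1-z$ for $z\ge h$. If $h\le\alpha$, then \eqref{mass} gives
\begin{equation}\label{low}
\int a_h\ge\int a_\alpha-(\alpha-h)\ge r+1-2\alpha+h.
\end{equation}

\smallskip\noindent\textbf{Case 1: $h\le\beta$.}
By \eqref{room}, $r\le2\alpha-1$ and $s\le2\beta-1$. Thinness gives $\int a_h+\int b_h\le h$. By \eqref{low} and its mirror, $h\le2\alpha+2\beta-2-r-s$. Since $J\ge F(h)=1-h$, (A3) holds.

\smallskip\noindent\textbf{Preparation for the case $h>\beta$.}
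We will prove one of the five alternatives other than (A3).

If $h\ge\alpha$, we may assume that $h=1$. To see this, restrict $g,a,b,\Psi$ to levels $z\le h$, and divide the variables and the values of $g$ and $\Psi$ by $h$. This preserves Proposition \ref{pot}, \eqref{sep} (with new constants $M,N$), and the monotonicity and left-continuity of $a$ and $b$. These are the only facts we use. Put $d=J-\Psi(h)\ge1-h$. By \eqref{mass}, the new values of $(\alpha,\beta,r,s,J,e)$ are
\[
h^{-1}\big(\alpha,\ \beta,\ r+d,\ s+d,\ J-d,\ e+2d-(1-h)\big).
\]
Each of the five alternatives is homogeneous, and persists when $r,s,e$ decrease and $J$ increases. So it passes from the new values to the old ones.

Thus either $\beta<h<\alpha$ or $h=1$. We may also assume that
\[
r,s,e>0,\qquad J<r+s.
\]
Let $\sigma=a_h$ and $\tau=b_h$, so that $\int\tau\ge s>0$. Let $[y_0,y_1]\subset[0,\beta]$ be the convex hull of $\supp\tau$. When $\int\sigma>0$, let $[x_0,x_1]\subset[0,\alpha]$ be that of $\supp\sigma$. Put
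\[
r_1=\int_0^{h-y_1}\sigma,\qquad p=r_1-(\beta-y_1).
\]
Suppose that $p>0$. Then \eqref{pack} at $y_1$ gives $p\le\int_0^{\beta-y_1}\sigma\le\beta-y_1-x_0$. Lemma \ref{sumset}(a) gives $F(\beta)\ge\int_{\beta-y_1}^{h-y_1}\sigma\ge p$. We also apply Lemma \ref{sumset}(b) to $\sigma1_{[0,h-y_1]}$ and $\tau$, whose $\star$-product vanishes outside $[0,h]$. In summary,
\begin{equation}\label{pfacts}
p>0\ \Longrightarrow\ \beta-y_1\ge p+x_0,\quad r_1\ge2p+x_0,\quad F(\beta)\ge p,\quad J\ge r_1+s.
\end{equation}
If $p\ge e$, these give $J\ge s+2e$ and $\alpha-r\ge F(\alpha)\ge e-(\alpha-\beta)$. Hence
\begin{equation}\label{pe}
p\ge e\ \Longrightarrow\ \text{(A4)}.
\end{equation}

\smallskip\noindent\textbf{Case 2: $\beta<h<\alpha$.}
Thinness on $[h-y_1,h]$ gives $\int\sigma+\int\tau\le r_1+y_1=p+\beta$. By \eqref{mass}, $\int\tau\ge s+1-h$. With \eqref{low}, this gives $p\ge e+1-\alpha\ge e$. So (A4) holds.

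\smallskip\noindent\textbf{Case 3: $h=1$.}
Now $\int\sigma=r$ and $\int\tau=s$. Put
\[
s_1=\int_0^{1-x_1}\tau,\qquad q=s_1-(\alpha-x_1),\qquad r_2=r-r_1,\qquad s_2=s-s_1.
\]
The mirror of \eqref{pfacts} gives
\begin{equation}\label{qfacts}
q>0\ \Longrightarrow\ \alpha-x_1\ge q+y_0,\quad s_1\ge2q+y_0,\quad J\ge r+s_1.
\end{equation}
By Lemma \ref{sumset}(a), for every $\zeta\in[0,1]$,
\begin{equation}\label{Fq}
F(\zeta)\ge\int_{\zeta-x_1}^{1-x_1}\tau\ge\min\{s_1,\ q+y_0+\alpha-\zeta\}.
\end{equation}
If $x_1+y_1\le1$, Lemma \ref{sumset}(b) would give $J\ge r+s$. So $x_1+y_1>1$. Thinness on $[1-y_1,x_1]$ gives $r_2+s_2\le x_1+y_1-1$, that is,
\[
e\le p+q.
\]
By \eqref{pe} we may assume $q>0$.

\smallskip\noindent\emph{Case 3a: $p\le0$.}
Then $q\ge e$. By \eqref{qfacts} and \eqref{Fq}, $J\ge r+2e$ and $F(\alpha)\ge e+y_0$. If no level in $[\beta,\alpha]$ is thin, then $F(\beta)\ge e+\alpha-\beta$, and \eqref{room} gives (A5).

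Otherwise let $\zeta\in[\beta,\alpha]$ be thin, and put $x'=\min\supp a_\alpha$. If $x'\le\zeta-\beta$, then \eqref{double} gives $J\ge s+2F(\zeta)\ge s+2e$. Also $r+e\le\alpha\le2\alpha-\beta$ by \eqref{room}, so (A4) holds.

Suppose that $x'>\zeta-\beta$. Thinness of $\zeta$, used on $[\zeta-\beta,\zeta]$, gives $\int_0^\zeta a_\alpha+\int b_\zeta\le\beta$. By \eqref{gmono} and Lemma \ref{sumset}(a), $\gamma\ge a_\alpha(\cdot-y_0)$ almost everywhere on $[0,\alpha]$. So $\int_\zeta^\alpha a_\alpha\le F(\zeta)-F(\alpha)+y_0$. With \eqref{mass},
\[
\beta\ge\big(r+F(\alpha)\big)-\big(F(\zeta)-F(\alpha)+y_0\big)+\big(s+F(\zeta)\big)\ge r+s+2e.
\]
So (A5) holds.

\smallskip\noindent\emph{Case 3b: $p>0$.}
Since $r_1,s_1>0$, we have $x_0<1-y_1$ and $y_0<1-x_1$. Thinness on $[1-y_1,1-y_0]$ and on $[x_0,x_1]$ gives
\[
y_1-y_0\ge s+r_2,\qquad x_1-x_0\ge r+s_2.
\]
With \eqref{pfacts} and \eqref{qfacts}, this yields
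\begin{equation}\label{holes}
\beta-s\ge p+x_0+r_2,\qquad\alpha-r\ge q+y_0+s_2.
\end{equation}
Apply Lemma \ref{sumset}(b) to $\sigma1_{[0,1-y_1]}$ and $\tau$. The first entry of the minimum is at least $r+s>J$, so $J$ is at least the second entry. With the mirror statement,
\begin{equation}\label{ruzsa}
J\ge s+r_1+\min(r_1,s),\qquad J\ge r+s_1+\min(s_1,r).
\end{equation}
As $J<r+s$, it follows that $r_2>\min(r_1,s)$ and $s_2>\min(s_1,r)$.

We claim that $s_2+y_0\ge p+\beta-\alpha$. If $s_2>r$, this is clear because $r\ge p$. Otherwise $s_2>s_1$, so $s<2s_2$. The mirror of \eqref{double} gives $r+s>J\ge r+2F(\alpha)-y_0$. Hence
\[
s_2+y_0\ge F(\alpha)\ge F(\beta)-(\alpha-\beta)\ge p+\beta-\alpha,
\]
which proves the claim. By \eqref{holes} and $e\le p+q$, we get $r+e\le2\alpha-\beta$. So (A4) holds unless $J<s+2e$, which we now assume.

By \eqref{pfacts} and \eqref{qfacts}, $2e+x_0\le r_1+s_1$. The first inequality in \eqref{ruzsa} then forces $\min(r_1,s)<s_1\le s$. Hence $r_1<s_1$ and $r_1<r_2$. The second inequality in \eqref{ruzsa} gives $J\ge r+s_1+r_1\ge r+2e$. By \eqref{double},
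\[
2F(\beta)\le J-s+x_0<\min\{2e,r\}+x_0.
\]
Thus $F(\beta)<s_1$ and $F(\beta)\le r_2+x_0$. The first of these and \eqref{Fq} give $F(\beta)\ge q+\alpha-\beta$. The second and \eqref{holes} then give $\beta-s\ge p+q+\alpha-\beta\ge e+\alpha-\beta$. So (A5) holds.
\end{proof}

\subsection{Conclusion}\label{dict}
Put $E^*=M+N-J$, so that $r=E^*-N$ and $s=E^*-M$. Put $\chi=\alpha+\beta-1$, so that $\kappa=\delta^{-\chi+o(1)}$. Substitution gives the following equivalences:
\begin{align*}
\text{(A0)}&\iff E^*\le\max\{M,N\},\\
\text{(A1)}&\iff3E^*\le2M+2N,\\
\text{(A2)}&\iff2E^*\le M+N+\chi,\\
\text{(A3)}&\iff E^*\le\min\{\tfrac23(M+N+\alpha+\beta),\ N+2\alpha,\ M+2\beta\}-1,\\
\text{(A4)}&\iff6E^*\le4M+3N+2\chi\ \text{ and}\\
&\qquad\quad6E^*\le\max\{2M+4N+6\alpha-2,\ 3M+3N+2\chi+\alpha\}.
\end{align*}
Alternative (A5) is the mirror of (A4). So the six alternatives say exactly that $\delta^{-E^*}$ is at most $\delta^{-o(1)}$ times the corresponding term of $\Sigma$, evaluated at $m=\delta^{-M}$ and $n=\delta^{-N}$.

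Since $\Sigma$ increases with $m$ and $n$, \eqref{MNE} and \eqref{EJ} give $\mathcal I\lessapprox\Sigma$. A line is $\delta$-incident to $O(1/\rho)$ points, a point is $\delta$-incident to $O(1/\epsilon)$ lines, and $\mathcal I\le mn$. This proves the upper bound in Theorem \ref{A}.

\section{The lower bound in Theorem \ref{A}}

Changing $m,n,\rho,\epsilon$ by factors $\delta^{o(1)}$ changes $\mathcal I$ by a factor $\delta^{o(1)}$: split $P$ and $L$ into $\delta^{-o(1)}$ admissible classes and keep the best pair. By compactness we may therefore assume that $\rho=\delta^\alpha$, $\epsilon=\delta^\beta$, $m=\delta^{-M}$ and $n=\delta^{-N}$, with fixed exponents and $\delta\to0$. Here $M\le2\alpha$ and $N\le2\beta$.

A configuration has \emph{type} $(r,s,J)$ if:
\begin{itemize}
\item it has $O(\delta^{-r-J})$ points and $O(\delta^{-s-J})$ lines, with bounded coordinates;
\item each $\rho$-ball contains $O(1)$ points and each $\epsilon$-ball contains $O(1)$ lines;
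\item there are $\gtrsim\delta^{-r-s-J}$ pairs with $|T-XY-S|\lesssim\delta$.
\end{itemize}
The constants are harmless. To remove them, apply $(X,T,Y,S)\mapsto(\lambda X,\lambda^2T,\lambda Y,\lambda^2S)$ with a small constant $\lambda$, and split into $O(1)$ classes. The duality $(X,T,Y,S)\mapsto(Y,-S,X,-T)$ provides the mirror of each construction.

\begin{lemma}\label{copies}
Suppose that type $(r,s,J_0)$ exists, that $J\ge J_0$, and that $r+J\le2\alpha$ and $s+J\le2\beta$. Then type $(r,s,J)$ exists.
\end{lemma}

\begin{proof}
For $(u,v,w)$ uniform in $[0,1]^3$, consider the maps
\[
(X,T)\mapsto(X+u,\ T+vX+w),\qquad(Y,S)\mapsto(Y+v,\ S+w-u(Y+v)).
\]
They preserve $T-XY-S$ and are uniformly bi-Lipschitz. The image of each point, and of each line, has bounded density. Take $\lceil\delta^{J_0-J}\rceil$ independent images of the configuration. For a given point of one copy, the expected number of points of other copies within distance $\rho$ is $O(\rho^2\delta^{-r-J})=O(1)$. The same holds for lines. Delete the points and lines with more than $K$ such neighbours. If $K$ is a large constant, each incidence within a copy survives with probability at least $1/2$.
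\end{proof}

The next lemma is a well-spaced form of the classical lattice example for the Szemer\'edi--Trotter theorem.

\begin{lemma}\label{lattice}
Let $m_0,n_0\to\infty$ with $m_0+n_0=o((m_0n_0)^{2/3})$, and let $\rho_1\rho_2\le1/m_0$. There are $O(m_0)$ points and $O(n_0)$ lines in $[0,1]^2$, with $\gtrsim(m_0n_0)^{2/3}$ exact incidences, such that each axis-parallel $\rho_1\times\rho_2$ rectangle contains $O(1)$ points and each $n_0^{-1/2}$-ball contains $O(1)$ lines.
\end{lemma}

\begin{proof}
Let $\mathcal U$ and $\mathcal V$ be the sets of primitive vectors of $\Z^3$, up to sign, of length at most $U=m_0^{1/3}$ and $V=n_0^{1/3}$, respectively. For primitive $\mathbf v$, the lattice $\Z^3\cap\mathbf v^\perp$ has covolume $|\mathbf v|$. It has a reduced basis with lengths $\lambda_1\le\lambda_2\le|\mathbf v|$ and $\lambda_1\lambda_2\sim|\mathbf v|$. So it has $O(R^2/|\mathbf v|)$ vectors of length at most $R$ if $R\ge\lambda_2$, and $\gtrsim R^2/|\mathbf v|$ primitive ones if $R\ge2\lambda_2$. If $V\le U$, summing over $|\mathbf v|\le V/2$ gives $\gtrsim U^2V^2$ orthogonal pairs in $\mathcal U\times\mathcal V$. The case $U\le V$ is symmetric.

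Next we count distinct $\mathbf u,\mathbf u'\in\mathcal U$ at angle at most $\theta$, with $|\mathbf u'|\le|\mathbf u|$. Write $\mathbf u\times\mathbf u'=j\mathbf v$ with $\mathbf v$ primitive, so that $|j\mathbf v|\le U^2\theta$. Given $\mathbf v$, there are $O(U^2\theta/|\mathbf v|)$ choices of $j$. There are $O(U^2/|\mathbf v|)$ choices of $\mathbf u$, since such a pair forces $\lambda_2\le U$. Then $\mathbf u'$ is determined modulo $\Z\mathbf u$, leaving $O(1)$ choices. Summing over $\mathbf v$ gives $O(U^6\theta^2)=O(m_0^2\theta^2)$ pairs.

Apply a uniformly random rotation to both sets. Keep the vectors of $\mathcal U$ parallel to some $(X,T,1)$, and those of $\mathcal V$ parallel to some $(Y,-1,S)$, with coordinates in $[0,1]$. Orthogonality means $T=XY+S$. Each orthogonal pair is kept with the same positive probability.

Call two points \emph{close} if $|X-X'|\le\rho_1$ and $|T-T'|\le\rho_2$. A kept pair at angle $\theta$ gives points at distance $\sim\theta$, and the direction of their difference has bounded density. So the pair is close with probability $O(\min(\rho_1,\rho_2)/\theta)$, and only if $\theta\lesssim\max(\rho_1,\rho_2)$. Summing over dyadic $\theta$, the expected number of close pairs is $O(m_0^2\rho_1\rho_2)=O(m_0)$. Likewise, the expected number of pairs of lines within distance $n_0^{-1/2}$ is $O(n_0)$.

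Delete the points and lines that belong to more than $K$ such pairs. On average this deletes $O(m_0/K)$ points and $O(n_0/K)$ lines. By the Szemer\'edi--Trotter theorem and Jensen's inequality, the expected number of lost incidences is $O(K^{-2/3}(m_0n_0)^{2/3}+m_0+n_0)$. Take $K$ to be a large constant.
\end{proof}

Define $E^*$ by $\min\{mn,m/\epsilon,n/\rho,\Sigma\}\sim\delta^{-E^*}$, and put
\[
r=E^*-N,\qquad s=E^*-M,\qquad J=M+N-E^*,\qquad e=r+s+1-\alpha-\beta.
\]
Then $J\ge0$, $r\le\alpha$ and $s\le\beta$. By the equivalences in Section \ref{dict}, one of (A0)--(A5) holds. We treat the first one that does.

\smallskip\noindent\emph{(A0).} By duality assume $E^*\le M$, and put $r'=\min\{M,\alpha\}$. One line carrying $\sim\delta^{-r'}$ points at spacing $\rho$ has type $(r',0,0)$. Lemma \ref{copies} gives type $(r',0,J')$ with $J'=\min\{M-r',N\}$. This suffices, because $r'+J'=\min\{M,N+\alpha\}\ge E^*$.

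\smallskip
In the other cases $r,s>0$. By Lemma \ref{copies}, it suffices to construct type $(r,s,J_0)$ for some $J_0\le J$.

\smallskip\noindent\emph{(A1).} Take $J_0=r+s$, and use Lemma \ref{lattice} with $m_0=\delta^{-2r-s}\le\rho^{-2}$, $n_0=\delta^{-r-2s}\le\epsilon^{-2}$ and $\rho_1=\rho_2=\rho$.

\smallskip\noindent\emph{(A2).} Take $J_0=0$, the points $(i\rho,0)$ for $0\le i<\delta^{-r}$, and the lines $(j\epsilon,0)$ for $0\le j<\delta^{-s}$. Every pair has $|XY|\le\delta^{1-e}\le\delta$.

\smallskip\noindent\emph{(A3).} Put $x=2\alpha-1-r\ge0$, $y=2\beta-1-s\ge0$ and $J_0=1-x-y\le J$. Since $e>0$, we have $x+y=\alpha+\beta-1-e\le\min\{\alpha,\beta\}$. Take the $\rho$-grid of points in $[0,\delta^x]\times[0,\delta^{x+y}]$ and the $\epsilon$-grid of lines in $[0,\delta^y]\times[0,\delta^{x+y}]$. Their sizes are $\sim\delta^{-r-J_0}$ and $\sim\delta^{-s-J_0}$. Every pair has $|T-XY-S|\le2\delta^{x+y}$. By pigeonholing, a vertical translation of the points makes a proportion $\gtrsim\delta^{J_0}$ of the pairs $\delta$-incident.

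\smallskip\noindent\emph{(A4).} Put $J_0=s+2e$. Since (A1) and (A2) fail, $r>2e>0$. Put
\[
y=\beta-s-e=1-\alpha+(r-2e)\in(0,1).
\]
Apply Lemma \ref{lattice} with
\[
m_0=\delta^{-4e-s},\qquad n_0=\delta^{-2e-2s},\qquad\rho_1=\delta^{1-y},\qquad\rho_2=\min\{1,\delta^{\alpha-y}\}.
\]
The condition $\rho_1\rho_2\le1/m_0$ says that $4e+s\le1+\alpha-2y$ or $4e+s\le1-y$. These are exactly the conditions $r+e\le2\alpha-\beta$ and $r+s+2e\le\alpha$ in (A4).

Now flatten the configuration by $(X,T,Y,S)\mapsto(X,\delta^yT,\delta^yY,\delta^yS)$. Since $\delta^yn_0^{-1/2}=\epsilon$, each $\epsilon$-ball contains $O(1)$ lines. Replace each point by a horizontal row of $\sim\delta^{-(r-2e)}$ points at spacing $\rho$. The rows have length $O(\rho_1)$ and the slopes are at most $\delta^y$. So a line through the original point passes within $O(\delta)$ of the whole row.

A $\rho$-ball meets only rows that come from an $O(\rho_1)\times O(\rho_2)$ rectangle of the original configuration, so it contains $O(1)$ points. There are $O(\delta^{-r-s-2e})$ points, $O(\delta^{-2s-2e})$ lines and $\gtrsim\delta^{-r-2s-2e}$ incidences. This is type $(r,s,J_0)$.

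\smallskip\noindent\emph{(A5).} This is the mirror of the previous construction. The proof of Theorem \ref{A} is complete. \qed

\begin{proof}[Proof of Corollary \ref{cor}]
(i) Take $\rho=\delta$, so that $\kappa=1/\epsilon$, and let $m=|P_k|$. Up to constant factors, $m$ and $n$ lie in the range of Theorem \ref{A}. Since $n\lesssim\epsilon^{-2}$, we have $(mn)^{2/3}\lesssim\epsilon^{-1/3}m^{2/3}n^{1/2}$. Bound $H'$ by its first entry if $n\le1/\epsilon$, and by its second entry otherwise. This gives
\[
km\lessapprox m+n+\epsilon^{-1/2}(mn)^{1/2}+\epsilon^{-1/3}m^{2/3}n^{1/2}+\delta^{1/3}\epsilon^{-2/3}(mn)^{2/3}.
\]
If $k\ge\delta^{-\eta}$ and $\delta$ is small, the term $m$ is absorbed on the left. Solving for $m$ and using $k\lesssim1/\epsilon$ proves the claim.

For $2\le k\le\delta^{-\eta}$, note that two lines at distance $d$ are both $\delta$-incident to $O(1/d)$ points of $P_k$. By $\epsilon$-separation, the sum of $1/d$ over all pairs of lines is $O(n^{3/2}/\epsilon)$. So $m\lesssim\delta^{-3\eta}n^{3/2}/(\epsilon k^3)$.

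(ii) If $\kappa\le1$, the last four terms of $\Sigma$ are at most $(mn)^{2/3}$. If $\kappa>1$ and $m=n=\kappa^{1/2}$, then $\mathcal I\approx\kappa$ by Theorem \ref{A}, because $\kappa\le\min\{1/\rho,1/\epsilon\}$.
\end{proof}

\end{document}
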